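# Kac–Moody groups without lattices, and Godement's criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complete Kac–Moody group, in the sense of Mathieu and Rousseau, over a finite field $\mathbb F_q$ of characteristic $p$. For Lorentzian Cartan matrices we prove the converse of the theorem of Carbone–Garland and Rémy: $G$ has a non-uniform lattice only if the growth series of its Weyl group converges at $1/q$. We deduce that over every finite field there are such groups with no lattice at all. For a class including all indecomposable symmetric and all right-angled matrices not of finite type, we prove that a lattice in $G$ is cocompact exactly when it has no element of order $p$. We also construct cocompact lattices in all right-angled Kac–Moody groups.

## 1. Introduction

Let $A=(a_{ij})_{i,j\in I}$ be a generalised Cartan matrix with Weyl group $W$, and put $W(t)=\sum_{w\in W}t^{\ell(w)}$. Let $q$ be a power of the prime $p$, and let $\Lambda$ be a split minimal Kac–Moody group over $\mathbb F_q$ with matrix $A$. We write
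$$G=\mathfrak G^{pma}_A(\mathbb F_q)$$
for the complete Kac–Moody group of Mathieu and Rousseau [Mat2, Rou]. It is locally compact and acts properly and chamber-transitively on the positive building of $\Lambda$. The completion of $\Lambda$ in the topology defined by this building is called the *building completion*.

### Previous results

* If $W$ is infinite and $W(1/q)<\infty$, the negative Borel subgroup of $\Lambda$ is a non-uniform lattice (Carbone–Garland [CG], Rémy [Ré]). Further lattices arise from involutions [GHM].
* If $A$ has an affine subdiagram whose Weyl group is not of type $\tilde A$, the building completion has no cocompact lattice (Caprace–Monod [CM, Remark 4.4]).
* Capdeboscq and Thomas [CT2] constructed cocompact lattices when $W$ is a free product of finite special subgroups, and when $W$ is right-angled and $q\not\equiv1\pmod 4$. They assume that $a_{ij}a_{ji}\ge4$ implies $|a_{ij}|,|a_{ji}|\geq 2$. They left the general right-angled case open. See also [RR].
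* They conjectured, for the building completion, an analogue of Godement's criterion: a lattice is cocompact if and only if it has no $p$-elements ([CT1], [CT2, §3.4]). This is known for $\mathrm{SL}_n(\mathbb F_q((t)))$. Capdeboscq, Hristova and Rumynin [CHR] proved it in rank 2, under mild assumptions, for their locally pro-$p$ completion.

To my knowledge, no non-compact complete Kac–Moody group was previously known to lack non-uniform lattices.

### New results

A subset $J\subset I$ is *spherical* if $W_J$ is finite. An edge $ij$ of the Dynkin diagram is *simple* if $a_{ij}=a_{ji}=-1$. Consider the following condition.

$(*)$ Every vertex is joined to some minimal non-spherical subset by a path of simple edges, possibly of length zero.

It holds whenever $A$ is indecomposable, $W$ is infinite, and no product $a_{ij}a_{ji}$ equals 2 or 3. This covers symmetric, right-angled and rank 2 matrices. It also holds in affine and compact hyperbolic type, and when $W$ is a nontrivial free product of special subgroups.

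**Theorem A.** *If $A$ satisfies $(*)$, then a lattice in $G$ is cocompact if and only if it has no element of order $p$.*

Call $A$ *Lorentzian* if it is symmetric, indecomposable, and has exactly one negative eigenvalue. Zero eigenvalues are allowed.

**Theorem B.** *If $A$ is Lorentzian, then $G$ has a non-uniform lattice if and only if $W(1/q)<\infty$.*

**Theorem C.**

1. *Let $A$ be simply laced and Lorentzian, with a subdiagram of type $\tilde D$ or $\tilde E$. Then $G$ has a lattice if and only if $W(1/q)<\infty$.*
2. *Suppose the diagram of $A$ contains the simply laced star with $m$ leaves as an induced subdiagram, where $\binom{m-2}{2}\ge q^3$ or $(m,q)=(6,2)$. Then $G$ has no lattice.*
3. *For fixed $q$, the proportion of simply laced diagrams on $n$ labelled vertices for which $G$ has a lattice tends to $0$ as $n\to\infty$.*

Let $A^\circ$ be obtained from $A$ by replacing $a_{ij}$ by $0$ whenever $i\neq j$ and $a_{ij}a_{ji}\ge4$.

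**Theorem D.** *If $A^\circ$ is of finite type, then for every $q$ some subgroup of $\Lambda$ acts freely on the chambers with finitely many orbits. It is a cocompact lattice in $G$ and in the building completion. In particular this holds whenever $W$ is right-angled.*

Theorems A–C rest on Theorem 3.1, which says that homogeneous elements of a Kac–Moody algebra with vanishing $p$-th power come from real roots. Its proof is a Smith-theoretic fixed point argument on the thick flag variety, using a Cousin filtration in the spirit of Kempf [Ke2].

### Scope

Theorems A–C concern the Mathieu–Rousseau completion. They therefore apply to all lattices of the building completion that lie in $\Lambda$. When $p>\max_{i\ne j}|a_{ij}|$, and so in all simply laced cases, the two completions are expected to coincide. This is the open Gabber–Kac simplicity problem [Mar2]. I do not solve it, so Theorems B and C remain conditional for general lattices in the building completion. Remark 4.1 proves Theorem A unconditionally for that completion for a smaller class of matrices.

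## 2. Initial terms

For the facts in this section see [Rou, §§2–3] or [Mar1, Chapter 8]. The choice of maximal torus plays no role.

Let $Q=\bigoplus\mathbb Z\alpha_i$ be the root lattice, $Q_+$ its positive cone, and $\Delta_\pm$ the positive and negative roots. The set
$$\Phi_w=\Delta_+\cap w\Delta_-$$
consists of $\ell(w)$ real roots. For a field $k$, let $\mathcal U_k$ be the Tits enveloping algebra. Its positive part $\mathcal U_k^+$ is generated by the divided powers $e_i^{(n)}$. The Lie algebra is $\mathfrak g_k\subset\mathcal U_k$, with real root vectors $e_\alpha$. We write $\dot w$ for the standard lift of $w\in W$.

The group $U(k)=\mathfrak U^{ma+}(k)$ consists of series $u=1+\sum_{\mu\ne0}u_\mu$, with $u_\mu\in\mathcal U_k^+$ of weight $\mu$. Each element is uniquely an ordered product of twisted exponentials $1+tb+t^2b^{[2]}+\cdots$. Here $b$ runs through a homogeneous basis of $\mathfrak n^+_{\mathbb Z}$, and $b^{[n]}$ has $n$ times the weight of $b$.

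The subgroup $U=U(\mathbb F_q)$ of $G$ is open and pro-$p$. Each standard parabolic subgroup is open and decomposes as $P_J=L_J\ltimes U_J$. Here $U_J\le U$ is compact, and $L_J$ is a complete Kac–Moody group with matrix $A_J$. On $U$, the projection $\pi_J:P_J\to L_J$ deletes all terms whose weight is not supported on $J$. Put $U^J=\pi_J(U)$.

Let $\mathcal T\subset\operatorname{Hom}(Q,\mathbb R)$ be the interior of the Tits cone, and write $\mu(x)$ for the pairing. Every $x\in\mathcal T$ equals $wx'$ with $x'$ dominant and $K=\{i:\alpha_i(x')=0\}$ spherical. For $r>0$ put
$$U_x=\dot wU_K\dot w^{-1},\qquad \mathfrak g_{x,r}=\bigoplus_{\alpha(x)=r}\mathfrak g_\alpha .$$
For each $M$, only finitely many roots satisfy $0\le\alpha(x)\le M$.

Transporting by $\dot w$, each $u\in U_x$ has an expansion $1+\sum u_\mu$ in which all weights satisfy $\mu(x)>0$. As in Moy–Prasad theory, define the *depth* and the *initial term* of $u\ne1$ by
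$$d_x(u)=\min\{\mu(x):u_\mu\ne0\},\qquad \operatorname{in}_x(u)=\sum_{\mu(x)=d_x(u)}u_\mu .$$
They have the following properties.

**(I1)** We have $\operatorname{in}_x(u)\in\mathfrak g_{x,d_x(u)}$, by the product decomposition.

**(I2)** If $\operatorname{in}_x(u)^p\ne0$, it equals $\operatorname{in}_x(u^p)$, because $u^p-1=(u-1)^p$. If $[\operatorname{in}_xu,\operatorname{in}_xu']\neq0$, it is the initial term of the group commutator.

**(I3)** Conjugation by $\dot w$ carries these data at $x$ to the data at $wx$. The root groups with $\alpha(x)=0$ normalise $U_x$, preserve $d_x$, and act on initial terms by the adjoint action. Conjugation by $U_x$ preserves initial terms.

**(I4)** For $x'$ near $x$ we have $u\in U_{x'}$, and $\operatorname{in}_{x'}(u)$ is the part of $\operatorname{in}_x(u)$ on whose weights $x'$ is smallest. For $u\in U$ and dominant $x\in\mathcal T$, we have $u\in U_x$ exactly when all weights of $u-1$ are positive at $x$.

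For a discrete subgroup $\Gamma\le G$ and $h\in G$, put $F_h=h^{-1}\Gamma h\cap U$. This is a finite $p$-group. If $U$ has measure one, then
$$\operatorname{vol}(\Gamma\backslash G)=\sum_{h\in\Gamma\backslash G/U}|F_h|^{-1}.\tag{1}$$
The subgroup $\Gamma$ is cocompact exactly when this sum has finitely many terms. Let $\mathcal E\subset U$ be the set of all elements of order $p$ in the groups $F_h$, $h\in G$.

## 3. Homogeneous nilpotent elements

**Theorem 3.1.** *Let $A$ be any generalised Cartan matrix, and let $k$ be algebraically closed of characteristic $p$. Let $x\in\mathcal T$ be dominant, put $K=\{i:\alpha_i(x)=0\}$, and let $r>0$. Suppose $y\in\mathfrak g_{x,r}$ satisfies $y^p=0$ in $\mathcal U_k$. Then there are $g\in U^K(k)$ and $w\in W$ such that all weights of $\operatorname{Ad}(g)y$ lie in $\Phi_w$.*

In particular, a nonzero imaginary root vector has nonzero $p$-th power. By (I2), the imaginary subgroup of $U$ is torsion-free.

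### Facts about the flag variety

Let $V_n$ be the Weyl module over $k$ with lowest weight $-n\rho$ and lowest weight vector $v_n$. Shift the weights so that $v_n$ has weight $0$. Then $\dot wv_n$ has weight $n\sigma_w$, where
$$\sigma_w=\rho-w\rho=\sum_{\alpha\in\Phi_w}\alpha .$$
In any fixed weight, $\mathcal U_k^+\to V_n$ is bijective for large $n$.

Let $R_n$ be the graded dual of $V_n$, where functionals on the weight $\mu$ space are given weight $\mu$. Let $\xi_w\in R_1$ be dual to $\dot wv_1$. We use the following results of Mathieu [Mat1, Mat2] and Kashiwara. They are collected, for arbitrary $A$ and with opposite signs, in [Kat, §1].

**(F1)** The space $R=\bigoplus_nR_n$ is a commutative ring and a $\mathcal U_k$-module. The Lie algebra acts by derivations and the $\dot w$ act by automorphisms. The homogeneous localisation $R_{(\xi_1)}$ is the coordinate ring of $U$. It is a polynomial ring on variables whose weights are the positive roots, with multiplicities.

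**(F2)** (Birkhoff decomposition.) Every point of $\operatorname{Proj}R$ over an algebraically closed field $k'\supset k$ is represented by vectors $(u\dot wv_n)_n$ with $u\in U(k')$ and $w\in W$.

**(F3)** The Demazure modules $V_n(w)=\mathcal U_k^-\dot wv_n$ increase with $w$ in the Bruhat order. They are stable under the $e_i^{(m)}$ when $s_iw<w$. Their annihilators form an ideal $I_w\subset R$. The Schubert variety $X_w=\operatorname{Proj}(R/I_w)$ satisfies
$$H^0(X_w,\mathcal O)=k,\qquad H^{>0}(X_w,\mathcal O)=0 .$$

By (F1), $\mathcal O_w:=R_{(\xi_w)}$ is a polynomial ring on variables with weights $w\Delta_+$. Exactly $\ell(w)$ of these variables have negative weight, their weights being the elements of $-\Phi_w$. Call them $t_1,\dots,t_{\ell(w)}$, and let $\mathfrak p_w$ be the ideal they generate. It contains every weight vector whose weight is not in $Q_+$.

### Proof of Theorem 3.1

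Suppose the conclusion fails. The *degree* of a vector of weight $\mu$ will mean $\mu(x)$. The element $y$ acts on $R$ and its localisations as a derivation $D$ of degree $-r$, with $D^p=0$.

For a $k[D]/(D^p)$-module $M$, let $\mathcal P(M)$ be the complex
$$M\xrightarrow{D}M\xrightarrow{D^{p-1}}M\xrightarrow{D}\cdots,$$
starting in position $0$. If $M$ is graded, give an element of degree $d$ the *total degree* $d+jpr$ in position $2j$, and $d+jpr+r$ in position $2j+1$. The differentials preserve total degree. For a complex $C$ of such modules, $\mathcal P(C)$ denotes the total complex.

Enumerate $W$ in an order $\prec$ in which $\operatorname{ht}\sigma_w$ is nondecreasing. By (F2), the sets $\{\xi_w\ne0\}$ cover $\operatorname{Proj}R$. Let $C$ be the ordered Čech complex of $\mathcal O$ for this cover, with products taken degree by degree. Place the constant Čech $0$-cochain $1$ in position $2j$. This gives a $2j$-cocycle $c_j$ of $\mathcal P(C)$, of total degree $jpr$.

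We show that $c_j$ is never a coboundary, and then that it is one for large $j$.

**Step 1: $c_j$ is not a coboundary.** The element $y$ is a polynomial in the $e_i^{(m)}$. By (F3), for each $w$ there is therefore $w'\ge w$ with $yV_n(w)\subset V_n(w')$ for all $n$. Thus $D(I_{w'})\subset I_w$.

Let $\widehat C$ be the inverse limit of the Čech complexes of the $X_w$, for the induced covers, along a cofinal chain in the Bruhat order. By the preceding paragraph, $D$ acts on $\widehat C$ with $D^p=0$, compatibly with restriction $C\to\widehat C$.

The transition maps are surjective, and each of these Čech complexes is a resolution of $k$ by (F3). Hence $k\to\widehat C$ is a quasi-isomorphism, and so is $\mathcal P(k)\to\mathcal P(\widehat C)$. The complex $\mathcal P(k)$ has zero differential. So the image of $c_j$ in $\mathcal P(\widehat C)$ is not a coboundary.

**Step 2: a filtration of $C$.** For each $w$, the cochains vanishing on all tuples with last entry $\prec w$ form a subcomplex. This gives a complete decreasing filtration. Its graded piece $C_w$ is the extended Čech complex
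$$\mathcal O_w\to\prod_{v\prec w}\mathcal O_w[(\xi_v/\xi_w)^{-1}]\to\cdots .$$
It computes the local cohomology of $\mathcal O_w$ along the finitely generated ideal $\mathfrak a=(\xi_v/\xi_w:v\prec w)$. This cohomology depends only on $\sqrt{\mathfrak a}$.

We claim $\sqrt{\mathfrak a}=\mathfrak p_w$. For $v\prec w$ we have $\sigma_v-\sigma_w\notin Q_+$, so $\mathfrak a\subset\mathfrak p_w$.

Conversely, take a geometric point of $\operatorname{Spec}\mathcal O_w$, represented by $(u\dot w'v_n)_n$. Then $\xi_{w'}$ does not vanish there, and any weight vector in $R_n$ not vanishing there has weight in $n\sigma_{w'}+Q_+$. Applying this to $\xi_w$ shows that $w'\preceq w$. At a zero of $\mathfrak a$ we must then have $w'=w$, and so all the $t_i$ vanish. This proves the claim. It also shows that every zero of $\mathfrak p_w$ has the form $(u\dot wv_n)_n$.

Consequently $C_w$ has just one nonzero cohomology group, namely
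$$M_w=H^{\ell(w)}(C_w)=(t_1\cdots t_{\ell(w)})^{-1}\,k[t_1^{-1},\dots,t_{\ell(w)}^{-1},\text{ other variables}].$$
All its degrees are at least $\sigma_w(x)$. Each of its elements is killed by a power of $\mathfrak p_w$.

**Step 3: some $f\in\mathcal O_w$ satisfies $D^{p-1}f\equiv1 \pmod{\mathfrak p_w}$.** No weight of $Dt_i$ lies in $Q_+$, so $D$ acts on $S=\mathcal O_w/\mathfrak p_w$. This ring has nonnegative degrees. Its degree zero part $S_0$ is finitely generated, and $D(S_0)=0$. Thus
$$\mathfrak t=D^{p-1}(S_{(p-1)r})$$
is an ideal of $S_0$. We must show that it is the unit ideal.

If not, it vanishes at a $k$-point $(u\dot wv_n)_n$ of $\operatorname{Spec}S$. Functions of degree zero do not change when $u$ is replaced by $g=\pi_K(u)$. So $\mathfrak t$ vanishes at $z=(g\dot wv_n)_n$.

By assumption, $\operatorname{Ad}(g^{-1})y$ has a weight outside $\Phi_w$. Hence $\operatorname{Ad}(\dot w^{-1}g^{-1})y$ has a nonzero component in $\mathfrak n_k^+$. It follows that $y\,g\dot wv_n\ne0$ for large $n$. Take such an $n$ divisible by $p$, and choose $a\in R_n$ of degree $n\sigma_w(x)+r$ that does not vanish on this vector.

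The function $\phi=a/\xi_w^n$ has degree $r$. Since $D(\xi_w^n)=0$, we have $(D\phi)(z)\ne0$. In $S$ we have $D^2\phi=0$, so
$$D^{p-1}(\phi^{p-1})=(p-1)!\,(D\phi)^{p-1}.$$
This element of $\mathfrak t$ does not vanish at $z$, a contradiction.

**Step 4: $c_j$ is a coboundary for large $j$.** Put $\tau=D^{p-1}f$, with $f$ as in Step 3. On $M_w$, multiplication by $\tau$ is invertible and commutes with $D$. As operators on $M_w$,
$$\tau=\operatorname{ad}(D)^{p-1}(f)=\sum_{i=0}^{p-1}D^ifD^{p-1-i}.$$
Hence $\ker D=\operatorname{im}D^{p-1}$ and $\ker D^{p-1}=\operatorname{im}D$ on $M_w$. The only cohomology of $\mathcal P(C_w)$ is therefore
$$H^{\ell(w)}(\mathcal P(C_w))=\ker(D|M_w),$$
and it lies in total degrees at least $\sigma_w(x)$.

The number $\sigma_w(x)$ is the sum of the values at $x$ of $\ell(w)$ distinct positive roots. Only finitely many positive roots have value below any given bound. So for large $j$, every $w$ of length $2j$ satisfies $\sigma_w(x)>jpr$.

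For such $j$, the group $H^{2j}(\mathcal P(C_w))$ vanishes in total degree $jpr$ for every $w$. We can therefore push $c_j$ into successively later steps of the filtration, each time subtracting the coboundary of a cochain in the current step. By completeness the sum of these cochains converges. So $c_j$ is a coboundary, contradicting Step 1. ∎

## 4. Proof of Theorem A

If a lattice has no element of order $p$, all the $F_h$ are trivial, and (1) shows that it is cocompact.

Conversely, suppose $\Gamma$ is cocompact and has an element of order $p$. This element fixes a point of the Davis realisation of the building, so it is conjugate into a spherical parabolic subgroup. That subgroup has $U$ as a Sylow pro-$p$ subgroup, so $\mathcal E\ne\emptyset$. Since $\Gamma\backslash G/U$ is finite, $\mathcal E$ is a finite union of $U$-conjugacy classes.

**Step 1: $\pi_J(\mathcal E)=\{1\}$ for every minimal non-spherical $J$.** Suppose $\mathcal E_J=\pi_J(\mathcal E)\setminus\{1\}$ is nonempty. We work in $L_J$, with root lattice $Q_J$. By minimality of $J$, every nonzero dominant $x\in\operatorname{Hom}(Q_J,\mathbb R)$ lies in the interior of the Tits cone of $W_J$.

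By [Kac, Theorem 4.3] there is $\delta\in Q_J$ with all coefficients positive and $\langle\delta,\alpha_i^\vee\rangle\le0$ for $i\in J$. Thus $w\delta\in\delta+Q_+$ for all $w\in W_J$.

For $u\in\mathcal E_J$, the formula for $d_x(u)$ defines a continuous nonnegative function on the dominant cone. This function depends only on the $U^J$-conjugacy class of $u$. So the ratio
$$d_x(u)/\delta(x)$$
attains a positive maximum at some pair $(u,x)$. Then $u\in U_x$, and $y=\operatorname{in}_x(u)\in\mathfrak g_{x,r}$ satisfies $y^p=0$.

Put $K=\{i\in J:\alpha_i(x)=0\}$. Let $L$ be the split reductive $\mathbb F_q$-group with maximal torus $\operatorname{Hom}(Q_J,\mathbb G_m)$ and simple roots indexed by $K$. It acts on $\mathfrak g_{x,r}$, and
$$\chi=-\sum_{v\in W_K}v\delta$$
is a character of $L$.

By Theorem 3.1, an $L(\overline{\mathbb F}_q)$-conjugate of $y$ has all its weights in some $\Phi_w$, with $w\in W_J$. The cocharacter $-\operatorname{ht}\circ w^{-1}$ is positive on $\Phi_w$ and on $\chi$. Hence $0$ lies in the closure of the geometric $L$-orbit of $(y,1)\in\mathfrak g_{x,r}\oplus\chi$.

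Since $\mathbb F_q$ is perfect, Kempf's theorem [Ke1, §4] gives an $\mathbb F_q$-rational cocharacter contracting $(y,1)$ to $0$. After conjugating by rational root elements of $L$, it becomes a cocharacter $\eta$ of the maximal torus with $\alpha_i(\eta)\ge0$ for $i\in K$. The same conjugation keeps $u$ in $\mathcal E_J$, because any preimage of $u$ in $\mathcal E$ lies in $U_K$.

Now $\eta$ is positive on the weights of $y$ and on $\chi$. Since $\delta(\eta)\le(v\delta)(\eta)$ for all $v\in W_K$, we get $\delta(\eta)<0$. For small $\varepsilon>0$, the point $x+\varepsilon\eta$ is dominant. Moving to it increases the depth of $u$, by (I4), and decreases $\delta$. This contradicts maximality.

**Step 2: $\pi_{\{i\}}(\mathcal E)=\{1\}$ for all $i$.** By Step 1 and $(*)$, it suffices to pass from $j$ to $i$ along a simple edge $ij$. Every nontrivial unipotent element of $\mathrm{SL}_3(\mathbb F_q)$ is conjugate to an upper unitriangular matrix with nonzero $\alpha_j$-entry. So if $u\in\mathcal E$ and $\pi_{\{i,j\}}(u)\ne1$, then some $P_{\{i,j\}}$-conjugate $u'\in\mathcal E$ has $\pi_{\{j\}}(u')\ne1$. This proves the step.

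**Step 3.** By Step 2, $\mathcal E\subset U_{\{i\}}$ for all $i$. Hence $\mathcal E$ is stable under conjugation by every $\dot s_i$. So every $W$-translate of a weight of $u-1$, for $u\in\mathcal E$, lies in $Q_+$.

But Theorem 3.1, applied to $\operatorname{in}_x(u)$ at a regular dominant $x$, shows that one such weight lies in some $\Phi_w$. This weight is made negative by $w^{-1}$, a contradiction. ∎

**Remark 4.1.** Suppose $A$ is symmetric, indecomposable, not of finite type, and has all entries at least $-2$. Then Theorem A also holds for the building completion.

Indeed, every minimal non-spherical $J$ is affine. If a cocompact lattice $\Gamma$ exists, $J$ has type $\tilde A_{n-1}$ by [CM, Remark 4.4]. The group induced on a $J$-residue has the image of $\mathrm{SL}_n(\mathbb F_q((t)))$ as a normal subgroup of finite index prime to $p$. Its elements of order $p$ are unipotent, so their conjugacy classes accumulate at $1$. They therefore lie in no cocompact lattice.

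Thus an element $u\in\Gamma$ of order $p$ acts trivially on each $J$-residue that it stabilises. By the argument of Step 2, it acts trivially on each panel that it stabilises. As it fixes a chamber, it fixes the whole building. This is impossible, since the kernel of the action has order prime to $p$.

## 5. Proof of Theorem B

If $W(1/q)<\infty$, the negative Borel subgroup is a non-uniform lattice [CG, Ré]. That statement depends only on the action on chambers, so it applies to $G$.

For the converse, we follow one element of order $p$ through a half-space of $W$ and use its initial term to distinguish double cosets in (1).

### 5.1. Hyperbolic geometry

Give $Q$ the form $(\alpha_i,\alpha_j)=a_{ij}$. Real roots have norm $2$ and imaginary roots have norm at most $0$. Let $E$ be $Q\otimes\mathbb R$ modulo the radical. It is a Minkowski space, and the image $\bar Q$ of $Q$ is an even lattice in it.

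There is $\delta\in Q_+$ with $(\delta,\alpha_i)<0$ for all $i$. Let $\mathbb H$ be the sheet of $\{(x,x)=-1\}$ containing a positive multiple of $-\delta$. For $x\in\mathbb H$ put $\mu(x)=(\mu,x)$. The hyperplanes
$$\gamma^\perp\subset\mathbb H,\qquad \gamma\in\bar Q,\quad 0<(\gamma,\gamma)\le6,$$
form a locally finite arrangement $\mathcal A$ containing all walls. Call the components of its complement *cells*.

Local finiteness of the walls gives $\mathbb H\subset\mathcal T$, and $W$ acts properly on $\mathbb H$. Fix a dominant point $x_0$ in a cell. Distinct real roots have distinct images in $E$, because they have opposite signs at some point of $Wx_0$.

If $\beta,\beta'$ lie in a $W$-translate of some $\Phi_w$, then
$$(\beta,\beta')\ge-1.\tag{2}$$
Otherwise $\mathbb N\beta+\mathbb N\beta'$ would contain infinitely many real roots, all lying in that finite set.

Suppose in addition that $\beta\ne\beta'$ and that $\beta(x)=\beta'(x)$ for some $x\in\mathbb H$. Then $\gamma=\beta'-\beta$ is nonzero in $E$ and orthogonal to $x$. Hence
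$$0<(\gamma,\gamma)\le6,\qquad x\in\gamma^\perp\in\mathcal A,\qquad \gamma^\perp\cap\beta^\perp\ne\emptyset .\tag{3}$$
The last assertion holds because $|(\beta,\beta')|\le1$.

Let $x$ lie in a cell, and let $u\in U_x$ have order $p$. By Theorem 3.1 and (3), $\operatorname{in}_x(u)$ is a multiple of a single real root vector $e_\beta$. By (I4), $\beta$ is constant on the cell. We call it the *leading root* of $u$ on that cell.

### 5.2. Crossing a hyperplane

**Lemma 5.1.** *Let $\sigma,\sigma'$ be cells adjacent along $H\in\mathcal A$. Let $x$ be a point of their common face lying on no other hyperplane of $\mathcal A$. Suppose $u$ has order $p$ and leading root $\beta$ on $\sigma$, and that $\beta(x)>0$.*

*(a) If $H$ is not a wall, the leading root of $u$ on $\sigma'$ is either $\beta$, or $\beta+\gamma$ with $\gamma^\perp=H$ and $(\gamma,\gamma)\le6$. The second case occurs only if $H$ meets $\beta^\perp$.*

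*(b) If $H=\alpha^\perp$ for a real root $\alpha$ positive on $\sigma$, then for some $t\in\mathbb F_q$ the conjugate of $u$ by $\exp(te_\alpha)$ has leading root $\beta$ on $\sigma'$.*

*Proof.* Every weight $\mu$ of $u-1$ satisfies $\mu(x)\ge\beta(x)>0$. So $u\in U_x$, and $y=\operatorname{in}_x(u)$ has a nonzero component $ce_\beta$. Part (a) follows from Theorem 3.1, (I4) and (3).

In case (b), Theorem 3.1 gives $t\in\overline{\mathbb F}_q$ such that the weights of
$$y'=\operatorname{Ad}(\exp te_\alpha)\,y$$
lie in a translate of some $\Phi_w$. On $\sigma$, the root $\beta$ is strictly smaller than every other weight of $y$. So $y'$ still has the component $ce_\beta$, and its other weights are larger than $\beta$ on $\sigma$.

By (3), any other weight differs from $\beta$ in $E$ by a positive multiple of $\alpha$ of norm at most $6$. As $\bar Q$ is even, this multiple is $\alpha$ itself. Thus the only other possible weight is $\beta+\alpha$, and it can occur only if $(\alpha,\beta)=-1$. In that case $[e_\alpha,e_\beta]=\pm e_{\alpha+\beta}$ and $\beta+2\alpha$ is not a root, so we can remove this weight by changing $t$. We may therefore assume $y'=ce_\beta$.

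If $(\alpha,\beta)\ge0$, the root group of $\alpha$ fixes $e_\beta$, and we may take $t=0$. If $(\alpha,\beta)=-m<0$, then $\operatorname{Ad}(\exp se_\alpha)e_\beta$ has the component $\pm s^me_{s_\alpha\beta}$. So $t$ is unique. It is then fixed by Frobenius, and lies in $\mathbb F_q$. Now apply (I3) and (I4). ∎

### 5.3. Leading roots in a finite group

**Lemma 5.2.** *If $\beta,\beta'$ are positive real roots with $(\beta,\beta')\le-2$, then $[e_\beta,e_{\beta'}]\neq0$ in characteristic $p$.*

*Proof.* Take a counterexample with $\operatorname{ht}\beta+\operatorname{ht}\beta'$ minimal. Then $y=e_\beta+e_{\beta'}$ satisfies $y^p=0$.

Say $\beta(x_0)\le\beta'(x_0)$. On the segment from $x_0$ to $s_{\beta'}x_0$, the root $\beta$ stays positive and $\beta'$ changes sign. So the set $\{x\in\mathcal T:\beta(x)=\beta'(x)>0\}$ is nonempty. Take a generic point $x$ of this set. If $x$ is on no wall, Theorem 3.1 contradicts (2).

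Otherwise $x$ is on exactly one wall $\alpha^\perp$, with $\alpha>0$, and $\beta'-\beta$ is proportional to $\alpha$. After exchanging $\beta$ and $\beta'$ if necessary, $\beta'=\beta+m\alpha$ with $m>0$. Comparing norms gives $m=-(\alpha,\beta)$ and $(\beta,\beta')=2-m^2$. So $m\ge2$, and the only real roots of the form $\beta+j\alpha$ are $\beta$ and $\beta'$.

Theorem 3.1 and (2) now give $\operatorname{Ad}(\exp te_\alpha)y=e_\beta$ for some $t$, which must be nonzero. Taking the component of weight $\beta+\alpha$ gives $[e_\alpha,e_\beta]=0$. So the pair $\alpha,\beta$ is a smaller counterexample. ∎

**Lemma 5.3.** *Let $u,u'$ be elements of order $p$ in a finite subgroup of $U$, with leading roots $\beta,\beta'$ at $x_0$. Then $(\beta,\beta')\ge-1$.*

*Proof.* Otherwise, by Lemma 5.2 and (I2), the commutator $u''$ of $u$ and $u'$ has initial term of weight $\mu=\beta+\beta'$. Here $(\mu,\mu)\le0$, so no multiple of $\mu$ is a real root. By Theorem 3.1, (I2) and induction, $(u'')^{p^n}$ has a nonzero initial term of weight $p^n\mu$ for every $n$. So $u''$ has infinite order, a contradiction. ∎

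### 5.4. A half-space on which the leading root is constant

Let $\Gamma$ be a non-uniform lattice. We must prove $W(1/q)<\infty$. If $\dim\mathbb H=1$, then $W$ is infinite dihedral and this is clear. Assume $\dim\mathbb H\ge2$.

The group $W$ acts irreducibly on $E$, since the diagram is connected. So it is a non-elementary discrete group, and its limit set $\mathcal L\subset\partial\mathbb H$ is perfect, minimal, and spans $E$.

The boundary of a hyperplane meets $\mathcal L$ in a nowhere dense subset. Indeed, any nonempty open subset of $\mathcal L$ contains the attracting point of a loxodromic element of $W$. A power of that element moves a finite spanning subset of $\mathcal L$ into the open subset.

The depth $d_{x_0}$ is unbounded on $\mathcal E$. Otherwise every $F_h$ would meet some fixed open subgroup of $U$ trivially. The orders $|F_h|$ would then be bounded, and $\Gamma$ would be cocompact by (1).

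Choose $u_n\in\mathcal E$ whose leading roots $\beta_n$ at $x_0$ satisfy $\beta_n(x_0)\to\infty$. After passing to a subsequence, $\beta_n/\beta_n(x_0)$ converges in $E$ to an isotropic vector. This vector is positive on $\mathbb H$ and defines a point $z\in\partial\mathbb H$. For any roots $\beta_n'$ with $\beta'_n-\beta_n$ bounded in $E$, the half-spaces $\{\beta_n'\le0\}$ shrink to $z$.

By Baire's theorem there is $z'\in\mathcal L\setminus\{z\}$ on the boundary of no hyperplane of $\mathcal A$. Choose small open half-spaces $O$ around $z'$ and $O'$ around $z$, with disjoint closures in $\mathbb H\cup\partial\mathbb H$, such that
$$\text{no hyperplane of }\mathcal A\text{ meets both }O\text{ and }O'.\tag{4}$$
This is possible by local finiteness. Hyperplanes meeting small neighbourhoods of both points pass through a fixed compact set, so there are finitely many of them, and none has $z'$ in its boundary.

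Choose $v_0\in W$ with $v_0x_0\in O$. Apply Lemma 5.1 to $u_n$ along a fixed sequence of adjacent cells from $x_0$ to $v_0x_0$. Each step changes the leading root by a bounded vector, so the positivity hypothesis holds throughout when $n$ is large. We obtain a conjugate of $u_n$ whose leading root $\beta$ at $v_0x_0$ satisfies $\{\beta\le0\}\subset O'$.

Translate by $v_0^{-1}$ and replace $\Gamma$ by a conjugate. Then (4) still holds, $x_0\in O$, and some $u\in\Gamma\cap U$ of order $p$ has leading root $\beta$ at $x_0$, with $\{\beta\le0\}\subset O'$.

Put $W_O=\{v\in W:vx_0\in O\}$. For $v\in W_O$, apply Lemma 5.1 along a generic segment in $O$ from the cell of $x_0$ to the cell of $vx_0$. By (4), the leading root never changes. The roots $\alpha$ used in part (b) are positive at $x_0$, so all conjugating elements lie in $U$. By (I3), we obtain $h_v\in U\dot v$ such that
$$h_v^{-1}uh_v\in U\ \text{ has leading root }v^{-1}\beta\text{ at }x_0.\tag{5}$$

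### 5.5. Counting double cosets

**Lemma 5.4.** *There is $M$ such that, for every double coset $\Gamma hU$ and every $l$, at most $M$ elements $v\in W_O$ of length $l$ satisfy $h_v\in\Gamma hU$.*

*Proof.* By (5), the corresponding roots $v^{-1}\beta$ are leading roots of elements of order $p$ in $F_h$. By Lemma 5.3, their pairwise products are at least $-1$.

For a positive real root $\alpha$, put $\operatorname{dp}\alpha=\min\{\ell(w):\alpha(wx_0)<0\}$. We claim that
$$|\operatorname{dp}(v^{-1}\beta)-\ell(v)|\le\operatorname{dp}\beta\qquad(v\in W_O).$$
The upper bound on $\operatorname{dp}(v^{-1}\beta)$ is the triangle inequality. For the lower bound, each of the $\ell(v)$ walls between $x_0$ and $vx_0$ misses $O'$ by (4). It therefore separates $O'$ either from $x_0$ or from $vx_0$. At most $\operatorname{dp}\beta$ walls do the former, which proves the claim. So $\operatorname{dp}$ takes boundedly many values on our roots.

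Suppose distinct positive real roots $\beta_1,\beta_2$ have product at least $2$. Their difference has norm at most $0$, so it has constant nonzero sign on $\mathbb H$. Their negative half-spaces are then strictly nested, and $\operatorname{dp}\beta_1\ne\operatorname{dp}\beta_2$.

Hence those of our roots with a given value of $\operatorname{dp}$ have pairwise products in $\{0,\pm1\}$. Choose among them a basis of their span. Two of them with the same products against this basis have mutual product $2$, and so coincide. There are therefore at most $4^{\dim E}$ of them.

Finally, the map $v\mapsto v^{-1}\beta$ is boundedly many-to-one on $W_O$. If $v^{-1}\beta=v'^{-1}\beta$, then $v'v^{-1}$ fixes $\beta$ and moves a point of $O$ into $O$. The orthogonal projection of $O$ to $\beta^\perp$ is bounded. By properness, only finitely many elements of $W$ have this property. ∎

Since $h_v\in U\dot v$, the subgroup $h_vUh_v^{-1}\cap U$ has index $q^{\ell(v)}$ in $h_vUh_v^{-1}$. Therefore
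$$|F_{h_v}|\le q^{\ell(v)}|F_1| .$$
In each double coset, apply this to a shortest $v$ and use Lemma 5.4:
$$\sum_{v\in W_O,\ h_v\in\Gamma hU}q^{-\ell(v)}\le\frac{2M|F_1|}{|F_h|}.$$
Summing over double cosets and using (1) gives $\sum_{v\in W_O}q^{-\ell(v)}<\infty$.

By minimality of $\mathcal L$, finitely many translates of $O$ contain all but finitely many points of $Wx_0$. So $W$ is the union of a finite set and finitely many translates of $W_O$. Hence $W(1/q)<\infty$. ∎

## 6. Proof of Theorem C

(1) For simply laced $A$, the subgroup $\Lambda$ is dense in $G$ [Rou, 6.11]. So $G$ maps onto the building completion with compact kernel. By [CM, Remark 4.4], which rests on arithmeticity in higher rank, $G$ has no cocompact lattice. Now apply Theorem B.

(2) A lattice in $G$ meets the open subgroup $P_J$ in a lattice, and this projects to a lattice in $L_J=P_J/U_J$. So it suffices to treat the star itself.

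Its Cartan matrix has eigenvalues $2$ and $2\pm\sqrt m$, the last two being simple. For $m\ge5$ it is therefore Lorentzian, and it contains $\tilde D_4$. By (1), it remains to show $W(1/q)=\infty$.

Let $s_0$ be the central generator. Consider the words
$$(s_0s_{a_1}s_{b_1})(s_0s_{a_2}s_{b_2})\cdots(s_0s_{a_n}s_{b_n}),$$
where each $\{a_j,b_j\}$ is a pair of distinct leaves and consecutive pairs are disjoint. The only braid moves that apply exchange $s_{a_j}$ and $s_{b_j}$. By Tits's solution of the word problem, these words represent at least $\binom{m-2}{2}^n$ elements of length $3n$. So $W(1/q)=\infty$ when $\binom{m-2}2\ge q^3$.

For $(m,q)=(6,2)$, use Steinberg's formula [Dav, Chapter 17]. If $W(1/q)$ is finite, its reciprocal equals $\sum_K(-1)^{|K|}/W_K(q)$, summed over spherical $K$. Here that sum is
$$\Big(\frac23\Big)^6-\frac13+\frac6{21}-\frac{15}{315}+\frac{20}{42525}<0 .$$
So $W(1/2)=\infty$.

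(3) The proportion of graphs on $n$ labelled vertices containing a given induced subgraph tends to $1$. Apply (2). ∎

## 7. Proof of Theorem D

Let $H$ be the simply connected Chevalley group of type $A^\circ$ over $\mathbb F_q$, with Weyl group $W^\circ$. For $w\in W^\circ$ put
$$Y_w=\Big(\prod_{\alpha\in\Phi_w}\exp(\mathbb F_qe_\alpha)\Big)\dot w\subset H .$$
Then $Y_{ww'}=Y_wY_{w'}$ whenever the lengths add.

By the Bruhat decomposition, $\Omega=\bigsqcup_wY_w$ is a set of representatives for the chambers of the finite building of $H$. We identify $\Omega$ with that building. By the product rule, each $K$-residue has the form $\omega\Omega_K$, where
$$\Omega_K=\bigsqcup_{w\in W^\circ_K}Y_w$$
lies in the simply connected subgroup $H_K$ of type $K$.

Suppose $|K|\le2$ and $K$ is spherical for $A$. Then $A_K=A_K^\circ$, so there are compatible canonical homomorphisms $\phi_K:H_K\to\Lambda$. Each identifies the building of $H_K$ with the standard $K$-residue of the building of $\Lambda$.

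Make $\Omega\times\Lambda$ into a chamber system by declaring
$$(\omega,g)\sim_i\big(\omega',\,g\,\phi_{\{i\}}(\omega^{-1}\omega')\big)\qquad\text{whenever }\omega\sim_i\omega' .$$
For $K$ as above, its $K$-residues are the sets
$$\{(\omega\omega',g\phi_K(\omega')):\omega'\in\Omega_K\},$$
where $\omega\Omega_K$ is a residue of $\Omega$ and $g\in\Lambda$. Let $B$ be the positive Borel subgroup of $\Lambda$. The map $(\omega,g)\mapsto gB$ sends each of these residues isomorphically onto a $K$-residue of $\Lambda/B$.

Every closed gallery in a building can be contracted through spherical residues of rank at most two [Ron, Theorem 4.3 and its proof]. So this map restricts to an isomorphism on each connected component of $\Omega\times\Lambda$.

The group $\Lambda$ acts freely on $\Omega\times\Lambda$ by left multiplication on the second factor, and the map to $\Lambda/B$ is equivariant. Let $\Gamma$ be the stabiliser of one component. It acts freely on that component, with one orbit for each element of $\Omega$. Hence $\Gamma$ acts freely on $\Lambda/B$ with exactly $|\Omega|=W^\circ(q)$ orbits. ∎
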